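# Knapp examples and sharp Fourier restriction in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi:[0,1]^d\to\mathbb R^n$ be any smooth map. We prove that for $q\ge\max(2,n-1)$ the $L^2\to L^q(B_R)$ norm of its extension operator is attained, up to a factor $R^\varepsilon$, by a Knapp example. No curvature is assumed. This determines the critical Stein–Tomas exponent of every smooth manifold of dimension at most three, in every codimension, and of every manifold whose codimension is large in terms of its dimension. We prove the same principle for $L^p$ data when $p>2$ and $q\ge np$. We also disprove two conjectures of Gan, Guth and Oh, which predict that bump functions on rectangles determine all restriction estimates.

## 1. Introduction

Let $n\ge2$, let $\Phi$ be a smooth map from a neighbourhood of $[0,1]^d$ to $\mathbb R^n$, and put
$$Ef(z)=\int_{[0,1]^d}e(z\cdot\Phi(u))f(u)\,du,\qquad e(x)=e^{2\pi ix}.$$
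Let $\sigma$ be the image under $\Phi$ of Lebesgue measure on the cube. If $C$ is an ellipsoid and $f=1_{\Phi^{-1}(C)}$, then $|Ef|\gtrsim\sigma(C)$ on a fixed dilate of the dual ellipsoid. This is Knapp's example. It shows that the norm of $E:L^p\to L^q(B_R)$ is at least a constant times
$$\mathrm{Kn}_{p,q}(\sigma,R)=\sup\big\{\sigma(C)^{1/p'}|C|^{-1/q}:\ C\text{ an ellipsoid containing a ball of radius }1/R\big\}.$$
In particular, a global estimate $E:L^p\to L^q(\mathbb R^n)$ requires $q\ge p'/\alpha_\Phi$, where
$$\alpha_\Phi=\sup\{\alpha\ge0:\ \sigma(C)\lesssim_\alpha|C|^\alpha\text{ for all ellipsoids }C\}.$$
The inequality defining $\alpha_\Phi$ is Oberlin's affine curvature condition [O, Gr]. The basic question of the $L^2$ theory is whether this is the only obstruction.

### Previous results

The answer is yes for hypersurfaces with nonzero curvature (Stein–Tomas), for curves of finite type [Dr, Ch2], and for convex hypersurfaces of finite line type (see [I]). The strongest general result is due to Ikromov and Müller [IM]. They found the sharp $L^2$ estimate, including the endpoint, for a large class of surfaces in $\mathbb R^3$ that contains all analytic ones. Li [L] treated affine surface measure on smooth surfaces in $\mathbb R^3$, with an $R^\varepsilon$ loss.

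In intermediate codimension, sharp results concern special classes:

- the quadratic manifolds of Christ and Mockenhaupt [Ch1, M];
- certain homogeneous manifolds [DI];
- certain monomial surfaces [BGZZ].

Bak, Lee and Lee [BLL] went beyond $L^2$ data by bilinear methods, under curvature hypotheses. Gan, Guth and Oh [GGO] obtained estimates, in general not sharp, for all quadratic manifolds. To my knowledge the Stein–Tomas exponent of a general analytic manifold was not known for any pair $(d,n)$ with $2\le d<n$ other than $(2,3)$.

### New results

Set
$$q_n(p)=\tfrac{p'}2\max(2,n-1)\quad(1<p\le2),\qquad q_n(p)=np\quad(2<p<\infty).$$

**Theorem 1.** For every smooth $\Phi$, every $1<p<\infty$, every finite $q\ge q_n(p)$ and every $\varepsilon>0$,
$$\mathrm{Kn}_{p,q}(\sigma,R)\lesssim\|E\|_{L^p\to L^q(B_R)}\lesssim_\varepsilon R^\varepsilon\,\mathrm{Kn}_{p,q}(\sigma,R)\qquad(R\ge1).$$

Let $Q=Q(d,n)$ be the sum of the degrees of the first $n$ nonconstant monomials in $d$ variables, listed by increasing degree.

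**Theorem 2.** The operator $E:L^p\to L^q(\mathbb R^n)$ is bounded for $q>\max(p'/\alpha_\Phi,\,q_n(p))$ and unbounded for $q<p'/\alpha_\Phi$. Moreover $\alpha_\Phi\le d/Q$. Consequently
$$\inf\{q:\ E:L^2\to L^q(\mathbb R^n)\text{ is bounded}\}=2/\alpha_\Phi$$
in each of the following cases:

1. $d\le3$ and $n>d$, for every smooth $\Phi$;
2. $d$ is arbitrary and $n\ge n_0(d)$, for every smooth $\Phi$ (one can take $n_0(4)=16$);
3. $d$ and $n$ are arbitrary, and $2/\alpha_\Phi\ge\max(2,n-1)$.

Theorem 2 also gives sharp exponents beyond $L^2$ data. The critical exponent is $p'/\alpha_\Phi$ whenever $2<p\le1+Q/(dn)$. This range is nonempty, for example, for every surface in $\mathbb R^n$ with $n\ge8$.

Theorem 1 follows from a uniform statement about measures. *Definable* will mean definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [DMM]. Let $B$ be the closed unit ball. We call a family $\{\sigma_t\}$ of finite measures definable if $\sigma_t(A(\xi+B))$ is a definable function of $t$, $A\in GL_n(\mathbb R)$ and $\xi\in\mathbb R^n$.

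By a theorem of Comte, Lion and Rolin [CLR], the volume of the fibres of a globally subanalytic family is a definable function of the parameter. So the images of Lebesgue measure on cubes under polynomial maps of bounded degree form a definable family. The image of a bounded subanalytic density on a closed cube under an analytic map is also definable. Write $E_\sigma f(z)=\int e(z\cdot\xi)f\,d\sigma$.

**Theorem 3.** Let $\mathcal M$ be a definable family of measures supported in a fixed ball, and let $p,q$ be as in Theorem 1. Uniformly for $\sigma\in\mathcal M$ and $R\ge1$,
$$\|E_\sigma f\|_{L^q(B_R)}\lesssim_\varepsilon R^\varepsilon\,\mathrm{Kn}_{p,q}(\sigma,R)\|f\|_{L^p(\sigma)}.$$

Here is one application. Gressman [Gr] proved that the affine measure on a compact piece of an analytic manifold satisfies $\sigma(C)\lesssim|C|^{d/Q}$, and its density is subanalytic. So for $d\le3$, Theorem 3 gives the affine restriction estimate $L^2(\sigma)\to L^{2Q/d}(B_R)$ with an $R^\varepsilon$ loss. This includes all analytic hypersurfaces in $\mathbb R^4$.

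We do not prove global estimates at the critical exponent, and we do not know whether the condition $q\ge n-1$ can be removed when $p=2$. In particular, the conjecture that all well-curved quadratic manifolds satisfy the best Stein–Tomas estimate [CLMP, Conjecture 1.16] is not settled here. For $p>2$ some condition on the exponents is necessary; see Section 8.

### The method

We induct on the size of the Fourier support, over all level sets of the mass of $\sigma$ in ellipsoids and all contractions of these sets. This class behaves well under anisotropic rescaling, which rules out concentration near hyperplanes. Outside boundedly many balls, each set in the class is a union of nearly flat pieces. On each piece, partitioning physical space gains an arbitrarily small factor. Knapp's condition is needed only for the remaining balls.

Several ideas are borrowed. Polynomial partitioning was introduced into restriction theory by Guth [G1]. O-minimality was applied to oscillatory integrals in [BGZZ]. Lemma 7 is in the spirit of the covering lemma of [GGO]. The passage from polynomials to smooth maps is as in [L], and Section 7 adapts Tao's $\varepsilon$-removal argument [T].

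## 2. The inductive statement

### Tools

We use the standard facts of o-minimal geometry [D], all of which are uniform in definable families. They are the finiteness of the number of components, definable choice, piecewise monotonicity, $C^1$ cell decomposition, and $\dim(\overline X\setminus X)<\dim X$. We also use the following four results.

* **Cuttings** [CF]. Given finitely many weighted hyperplanes and $r\ge1$, one can subdivide $\mathbb R^n$ into $O(r^n)$ possibly unbounded simplices such that the hyperplanes meeting the interior of any one simplex carry at most $1/r$ of the total weight.
* **Polynomial partitioning** [G2]. Given $N$ varieties of dimension at most $k$ and bounded complexity in $\mathbb R^a$, there is a polynomial $P\ne0$ of degree at most $r$ such that each of the $O(r^a)$ components of $\{P\ne0\}$ meets $O(r^{k-a}N)$ of the varieties. Repetitions are allowed, since copies can be made distinct by adjoining different $k$-planes.
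* **Uniform sampling** [VC]. A probability measure can be approximated by empirical measures, uniformly over all semialgebraic sets of a given complexity.
* **Rubio de Francia's inequality** [R]. If $2\le p<\infty$ and $P_J$ are the Fourier projections to disjoint intervals of $\mathbb R$, then $\sum_J\|P_Jg\|_p^p\lesssim\|g\|_p^p$.

### Level sets

Through Section 6, fix $\mathcal M$, $\varepsilon>0$, and exponents with $0<\alpha<p'/s$ such that
$$\text{either}\quad p=2,\ s>\max(2,n-1),\qquad\text{or}\quad p>2,\ s>np.$$
Implicit constants may depend on these data.

Given a nonzero $\sigma\in\mathcal M$ and $R\ge1$, call $A\in GL_n(\mathbb R)$ *allowed* if $\|A^{-1}\|\le R$. Put
$$\kappa=\sup_{\xi,\ A\text{ allowed}}\frac{\sigma(A(\xi+B))}{|\det A|^\alpha},\qquad Y_{A,v}=\{\xi:\ \sigma(A(\xi+B))\ge v\kappa|\det A|^\alpha\}\quad(v>0).$$
Let $\mathcal Y(v)$ consist of all sets $\tau Y_{A,v}$ with $0<\tau\le1$, as $\sigma$, $R$ and the allowed matrix $A$ vary. These sets are compact, and they are **empty if $v>1$**. They lie in one definable family, independent of $v$. Each $\mathcal Y(v)$ is invariant under rotations.

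We say that $F$ has *spectrum in* $S$ if $\widehat F=0$ almost everywhere off $S$. For $D\ge1$, let $\beta(D)$ be the least constant such that
$$\|F\|_{L^s(B)}\le\beta(D)\,v^{-1/p'}\|\widehat F\|_p$$
whenever $Y\in\mathcal Y(v)$ and $F$ has spectrum in a subset of $Y+B$ of diameter at most $D$. Since only $v\le1$ matters, Hölder's inequality gives $\beta(D)\lesssim D^n$.

**Proposition 4.** $\beta(D)\lesssim D^\varepsilon$.

We record two elementary estimates. First, suppose that the spectrum of $F$ lies in $Y+\rho B$ and has diameter at most $\rho D$. Split it into $O_\rho(1)$ pieces of diameter at most $D$, each lying in a translate of $Y+B$. Modulating and translating $F$, we get for every $z$
$$\|F\|_{L^s(z+2B)}\lesssim_\rho\beta(D)v^{-1/p'}\|\widehat F\|_p.\tag{1}$$

Second, fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $2B$ and $\operatorname{supp}\widehat\psi\subset B$. For a finite measure $\lambda$ and an invertible diagonal matrix $L$, put
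$$G(z)=\psi(z)E_\lambda g(Lz),\qquad m(\eta)=\lambda(L^{-1}(\eta+B)).$$
Then $\widehat G(\eta)=\int\widehat\psi(\eta-L\xi)g\,d\lambda$, which vanishes where $m=0$. By Hölder's inequality,
$$|\widehat G(\eta)|^p\lesssim m(\eta)^{p-1}\int_{|\eta-L\xi|\le1}|g|^p\,d\lambda.$$
Integrating in $\eta$ gives
$$\|\widehat G\,1_{\{m\le t\}}\|_p\lesssim t^{1/p'}\|g\|_{L^p(\lambda)}.\tag{2}$$

### Proposition 4 implies Theorem 3

Let $p\ge2$ and $q\ge q_n(p)$. Choose $\alpha$ slightly smaller than $p'/q$, and then $s$ with $q<s<p'/\alpha$. Since the supports lie in a fixed ball, $\kappa^{1/p'}\lesssim\mathrm{Kn}_{p,q}(\sigma,R)$.

Let $\|f\|_{L^p(\sigma)}=1$ and $G(z)=\psi(z)E_\sigma f(Rz)$. For $v=1,\frac12,\frac14,\dots$, let $\widehat G_v$ be the restriction of $\widehat G$ to the set where $v\le m/(\kappa R^{-n\alpha})<2v$. This set lies in $Y_{I/R,v}$ and has diameter $O(R)$. By (2), together with Proposition 4 or Hölder's inequality,
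$$\|G_v\|_{L^s(B)}\lesssim\min(R^\varepsilon,R^nv^{1/p'})\,(\kappa R^{-n\alpha})^{1/p'}.$$
Summing in $v$, using $q<s$ and rescaling, we obtain
$$\|E_\sigma f\|_{L^q(B_R)}\lesssim R^{2\varepsilon+n(1/q-\alpha/p')}\kappa^{1/p'}.$$
The exponent of $R$ is arbitrarily small. The case $p<2$ follows by interpolating the estimate $L^2\to L^{2q/p'}$ with $L^1\to L^\infty$. ∎

### Theorem 3 implies Theorem 1

The operators $E$ and $E_\sigma$ have the same norms, by conditional expectation on $\Phi$. Divide $[0,1]^d$ into $O(R^{d\varepsilon})$ cubes of side at most $R^{-\varepsilon}$. On each cube, the Taylor polynomial $\Phi_0$ of degree $\lceil2/\varepsilon\rceil$ satisfies $|\Phi-\Phi_0|\le1/R$ once $R$ is large.

Let $\sigma_0$ be the image under $\Phi_0$ of Lebesgue measure on that cube. These measures lie in a definable family that depends only on $d,n,\varepsilon$. Doubling the ellipsoids shows that $\mathrm{Kn}_{p,q}(\sigma_0,R)\lesssim\mathrm{Kn}_{p,q}(\sigma,R)$. For $|z|\le R$, expand
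$$e(z\cdot(\Phi-\Phi_0))=\sum_kc_k\,(z/R)^k\,(R(\Phi-\Phi_0))^k,\qquad\sum_k|c_k|\lesssim1,$$
where $k$ runs over multi-indices. Apply Theorem 3 to each term and sum over the cubes. The total loss is $R^{(d+1)\varepsilon}$. ∎

## 3. No concentration near hyperplanes

**Lemma 5.** There is $\gamma>0$ such that, for $F$ as in (1), every hyperplane $H$ and every $0<\delta\le1$,
$$\|F\|_{L^s(B\cap(H+\delta B))}\lesssim_\rho\delta^\gamma\beta(D)v^{-1/p'}\|\widehat F\|_p.$$

*Proof.* Splitting as in (1), we may assume $\rho=1$. After a rotation and a translation it suffices to estimate $F$ on $L(2B)$, where $L=\operatorname{diag}(\delta,1,\dots,1)$. Write $Y=\tau Y_{A,v}$.

Let $G(z)=\psi(z)F(Lz)$, and take $\lambda$ in (2) to be Lebesgue measure on $Y+B$. Then $m\lesssim1/\delta$. Divide $\{m>0\}$ into the sets $S_1=\{0<m\le1\}$ and $S_t=\{t/2<m\le t\}$ for $t=2,4,\dots$. The matrix $AL^{-1}$ is allowed. We claim that, for suitable constants $c_0,C_0>0$,
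$$S_t\subset\tau Y_{AL^{-1},\,c_0tv\delta^\alpha}+C_0B.\tag{3}$$

Fix $\eta\in S_t$ and put $Y^*=Y\cap L^{-1}(\eta+2B)$, which is nonempty. We first find $\gtrsim t$ points of $\tau^{-1}Y^*$ that are $3$-separated and whose images under $L$ lie in a set of diameter $O(1)$. For bounded $t$, one point suffices.

Suppose that $t$ is large. The projection of $Y^*$ to the first axis is a union of $O(1)$ intervals, and its unit neighbourhood has length $\gtrsim t$. By definable choice and monotonicity, there are an interval $J$ with $t\lesssim|J|\le4/\delta$ and a map $y:J\to Y^*$ with $y_1(x)=x$ whose coordinates are all monotone. The total variation of the last $n-1$ coordinates is at most $4n$.

Cut $J$ into $\lceil1/\tau\rceil$ equal intervals. On one of them, say $J'$, this variation is at most $4n\tau$. Also $\tau t\lesssim|J'|\le4\tau/\delta$. The required points can therefore be chosen in $\tau^{-1}y(J')$.

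These points belong to $Y_{A,v}$, and the unit balls around them are disjoint. Hence, for some $\zeta$ with $|\tau\zeta-\eta|\le2$,
$$\sigma\big(AL^{-1}(\zeta+O(1)B)\big)\gtrsim tv\kappa|\det A|^\alpha=tv\delta^\alpha\kappa|\det(AL^{-1})|^\alpha.$$
Covering $\zeta+O(1)B$ by $O(1)$ unit balls proves (3).

Let $\widehat G_t=\widehat G1_{S_t}$. The spectrum of $G_t$ has diameter at most $D+2$. By (1), (2) and (3),
$$\|G_t\|_{L^s(2B)}\lesssim\beta(D)(tv\delta^\alpha)^{-1/p'}t^{1/p'}\|\widehat F\|_p.$$
The powers of $t$ cancel. Summing in $t$ and rescaling gives the factor $\delta^{1/s-\alpha/p'}\log(2/\delta)$. Since $1/s>\alpha/p'$, the lemma follows. ∎

## 4. Reduction to flat sets

Let $1\le j\le n$ and $\rho,K\ge1$. We say that $S$ is **$(j,\rho,K)$-flat along $Y$** if it is a union of at most $(3nK)^{n^2}$ definable sets $S_\nu$, and there are $j$-dimensional subspaces $W_\nu$ such that:

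* the sets $S_\nu^+=S_\nu+(W_\nu\cap KB)$ are pairwise disjoint;
* their union $S^+$ lies in $Y+\rho B$;
* $|S^+\cap(\xi+rB)|\le\rho r^j$ for all $\xi$ and all $1\le r\le K$.

Put
$$M(D)=\sup_{1\le D'\le D}(D/D')^\varepsilon\beta(D').$$

**Proposition 6.** For all $j$, $\rho$ and $\theta>0$ there is a $K$ with the following property. Let $Y\in\mathcal Y(v)$ and $D\ge K$. Suppose that the spectrum of $F$ has diameter at most $D$ and lies in a set that is $(j,\rho,K)$-flat along $Y$. Then
$$\|F\|_{L^s(B)}\le\theta M(D)v^{-1/p'}\|\widehat F\|_p.$$

This is proved in Sections 5 and 6. We apply it through the next lemma, in which it is essential that $N$ does not depend on $K$.

**Lemma 7.** Let $\mathcal X$ be a definable family of compact sets of dimension at most $j$, where $j\ge1$. There is an $N$ such that, for all $\rho,K\ge1$, there are $\rho'\ge1$ and a definable family $\mathcal X'$ of compact sets of dimension less than $j$ with the following property. Each $X\in\mathcal X$ contains some $X'\in\mathcal X'$ such that $(X+\rho B)\setminus(X'+\rho'B)$ is covered by $N$ sets that are $(j,C_n\rho^n,K)$-flat along $X$.

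*Proof.* Sort the points where $X$ is a $C^1$ manifold of dimension $j$ according to the largest Plücker coordinate of the tangent plane. By Cramer's rule and cell decomposition, $X$ is, up to a set of smaller dimension, a union of at most $N$ graphs $\{(x,g(x)):x\in U\}$. Here $U$ is open in a coordinate $j$-plane, $g$ is $C^1$, and the entries of $Dg$ lie in $[-1,1]$.

Fix one such graph. Partition the possible values of $Dg$ into at most $(3nK)^{n^2}$ cubes of side at most $1/(nK)$. Let $U_\nu$ be the interior of the set where $Dg$ lies in the $\nu$th cube, and let $\Gamma_\nu$ be the graph over $U_\nu$. Let $W_\nu$ be the graph of one matrix in that cube.

Let $X'$ be the closure of the union of $X\setminus\bigcup\Gamma_\nu$ and the frontiers $\overline{\Gamma_\nu}\setminus\Gamma_\nu$, taken over all $N$ graphs. It has dimension less than $j$ and is uniformly definable.

Put $\ell=10(K+\rho)$, and let $\Gamma_\nu^\circ$ consist of the points of $\Gamma_\nu$ at distance more than $n\ell$ from $X'$. If $(x,g(x))\in\Gamma_\nu^\circ$, then $U_\nu$ contains the ball of radius $\ell$ about $x$. Otherwise a segment from $x$ to $\partial U_\nu$ would lift to a path of length at most $n\ell$ ending in $X'$. For $|h|\le\ell$, the point $(x+h,g(x+h))$ is therefore within $|h|/K$ of the corresponding point of the plane $(x,g(x))+W_\nu$.

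Set $S_\nu=\Gamma_\nu^\circ+\rho B$. By the last estimate, $S_\nu^+\subset X+(\rho+1)B$. Since the $U_\nu$ are disjoint, distinct sets $S_\nu^+$ are more than $2K$ apart. In a ball of radius $K$, the set $S^+$ lies within $O(\rho)$ of a single $j$-plane. So $\bigcup_\nu S_\nu$ is $(j,C_n\rho^n,K)$-flat along $X$. The covering property holds with $\rho'=n\ell+\rho$. ∎

*Proof of Proposition 4.* Start with $X_n=Y$ and $\rho_n=1$. For $j=n,\dots,1$ proceed as follows.

- Lemma 7 gives a number $N_j$.
- Proposition 6, with parameters $j$, $C_n\rho_j^n$ and $\theta=1/(2nN_j)$, gives $K_j$.
- Lemma 7 then gives $X_{j-1}\subset X_j$ and $\rho_{j-1}$.

All these constants are independent of $Y$, $v$ and $D$.

Thus $Y+B$ is covered by $N_j$ flat sets of each dimension $j$, together with $X_0+\rho_0B$, where $X_0$ has $O(1)$ points. Split $\widehat F$ accordingly, using indicator functions. The last piece has spectrum of measure $O(1)$, so it is bounded pointwise by $C\|\widehat F\|_p\le Cv^{-1/p'}\|\widehat F\|_p$. For $D\ge\max K_j$ we conclude that
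$$\beta(D)\le\tfrac12M(D)+C.$$
For smaller $D$ this holds after increasing $C$. Multiply by $D^{-\varepsilon}$ and take the supremum over $D\le D_0$. Since $M(D_0)$ is finite, we get $D_0^{-\varepsilon}M(D_0)\le2C$. ∎

## 5. Proof of Proposition 6 for $p=2$

Suppose that the proposition fails for some $j,\rho,\theta$. Then there is a sequence of counterexamples with $K\to\infty$, normalized so that
$$\|F\|_2=1,\qquad\|F\|_{L^s(B)}>\theta\Lambda,\qquad\Lambda=M(D)v^{-1/2}.$$
We suppress the dependence of $F,Y,D,v$ on $K$. Constants may now depend on $\rho$.

### Step 1. Wave packets

Let $\widehat F_\nu=\widehat F1_{S_\nu}$, and let $\Pi_\nu$ be the orthogonal projection onto $W_\nu\cong\mathbb R^j$. Fix a Schwartz function $\phi\ge0$ on $\mathbb R^j$ whose Fourier support lies in the unit ball and whose integer translates sum to $1$. For $\omega=(\nu,k)$ with $k\in\mathbb Z^j$ and $|k|\le2K$, put
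$$F_\omega(z)=F_\nu(z)\,\phi(K\Pi_\nu z-k),\qquad T_\omega=\{z:\ \Pi_\nu z=k/K\}.$$

The planes $T_\omega$ lie in the compact space $\mathcal G$ of affine $(n-j)$-planes that meet $2B$. Give $\omega$ the mass $m_\omega=\int|F_\nu|^2\phi(K\Pi_\nu z-k)\,dz$. The total mass is at most $1$. Passing to a subsequence, we may assume that $\sum m_\omega\delta_{T_\omega}$ converges weakly to a measure $\mu$ on $\mathcal G$.

For any set $\mathcal S$ of indices, $F_{\mathcal S}=\sum_{\omega\in\mathcal S}F_\omega$ has spectrum in a subset of $S^+$ of diameter at most $3D$. Since the $S_\nu^+$ are disjoint,
$$\|F_{\mathcal S}\|_2^2\le m(\mathcal S):=\sum_{\omega\in\mathcal S}m_\omega.$$
We have two bounds:
$$\|F_{\mathcal S}\|_{L^s(B)}\lesssim\Lambda\,m(\mathcal S)^{1/2},\tag{4}$$
$$\|F_{\mathcal S}\|_{L^s(z_0+r^{-1}B)}\lesssim r^{j/2-n/s-\varepsilon}\Lambda\,m(\mathcal S)^{1/2}\qquad(1\le r\le K).\tag{5}$$

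The first follows from (1). For the second, let $G(z)=\psi(z)F_{\mathcal S}(z_0+z/r)$. Its spectrum lies in $r^{-1}Y+(\rho+1)B$ and has diameter at most $5D/r$. By (2) and the volume bound on $S^+$, we have $\|G\|_2\lesssim r^{j/2}m(\mathcal S)^{1/2}$. Now apply (1), using that $r^{-1}Y\in\mathcal Y(v)$ and $\beta(D/r)\le r^{-\varepsilon}M(D)$. This is the reason for including contractions in $\mathcal Y(v)$.

### Step 2. Null sets of incidences

A *step set with $N$ pieces* is a set $\Omega=\bigcup_{i=1}^NX_i\times\mathcal T_i$, where the $X_i\subset B$ are disjoint Borel sets and the $\mathcal T_i\subset\mathcal G$ are closed. Define
$$\|\Omega\|=\limsup_{K\to\infty}\ \Lambda^{-1}\sup_{\mathcal S}\Big\|\sum_{\omega\in\mathcal S}1_\Omega(z,T_\omega)F_\omega(z)\Big\|_{L^s(B)}.$$
By (4) and weak convergence,
$$\|\Omega\|^s\lesssim\sum_i\mu(\mathcal T_i)^{s/2}.\tag{6}$$
If every $X_i$ has diameter at most $1/r$, then (5) gives
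$$\|\Omega\|^s\lesssim r^{js/2-n-\varepsilon s}\sum_i\mu(\mathcal T_i)^{s/2}.\tag{7}$$

The union of $\Omega$ with another step set $\Omega'$ is a step set, and
$$\|\Omega\cup\Omega'\|\le\|\Omega\|+(N+1)\|\Omega'\|.\tag{8}$$
To see this, write $1_{\Omega\cup\Omega'}=1_\Omega+1_{\Omega^c}1_{\Omega'}$. On each $X_i$, and on the complement of their union, the factor $1_{\Omega^c}$ only changes the set $\mathcal S$.

Call a compact subset of $B\times\mathcal G$ **null** if it lies in the relative interior of step sets $\Omega$ with $\|\Omega\|$ arbitrarily small. Null sets have the following properties.

* (a) Closed subsets and finite unions of null sets are null.
* (b) Let $\mathcal I_0\subset\mathcal I$ be compact. If $\mathcal I_0$ and all compact subsets of $\mathcal I\setminus\mathcal I_0$ are null, then $\mathcal I$ is null.
* (c) The set $(B\cap H)\times\mathcal G$ is null for every hyperplane $H$.

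Property (a) follows from (8). For (b), first cover $\mathcal I_0$ by $\Omega$, then cover $\mathcal I\setminus\operatorname{int}\Omega$ by $\Omega'$, and use (8). Property (c) is Lemma 5.

**Claim.** Every compact semialgebraic subset $\mathcal I$ of $\mathcal I_*=\{(z,T)\in B\times\mathcal G:\ z\in T\}$ is null.

The claim gives the desired contradiction. Indeed, choose a step neighbourhood $\Omega$ of $\mathcal I_*$ with $\|\Omega\|<\theta/2$. Off $\Omega$, the distance from $z$ to $T$ is bounded below. So on $B$, for every $h$,
$$\Big|F(z)-\sum_\omega1_\Omega(z,T_\omega)F_\omega(z)\Big|\lesssim_{h,\Omega}K^{-h}\sum_\nu|F_\nu(z)|.$$
There are $O(K^{n^2})$ values of $\nu$, and $\|F_\nu\|_{L^s(B)}\lesssim\Lambda$ by (1). Hence $\|F\|_{L^s(B)}\le(\theta/2+o(1))\Lambda$, contrary to our assumption.

### Step 3. Localization

We prove the claim by induction on $\dim\mathcal I$, starting from the empty set. By the induction hypothesis and (b), we may discard any semialgebraic subset of smaller dimension. By (a), we may then pass to an arbitrarily small closed semialgebraic neighbourhood of a remaining point. These reductions may be repeated.

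Recall that *Nash* means semialgebraic and real analytic. By stratification and the constant rank theorem, we may assume that $\mathcal I$ lies in a Nash manifold $\mathcal J\subset Z\times\mathcal P$ of the same dimension, where:

- $Z\subset\mathbb R^n$ is a connected Nash manifold, and $\mathcal P$ is a Nash manifold of planes;
- both projections of $\mathcal J$ are submersions;
- $z\in T$ for all $(z,T)\in\mathcal J$.

Let $l=\dim Z$, and let $c$ be the codimension of $\mathcal J$ in $Z\times\mathcal P$. The fibres
$$Z_T=\{z:(z,T)\in\mathcal J\}\subset Z\cap T$$
have dimension $l-c$. Therefore
$$l-c\le n-j.\tag{9}$$
By (c) we may assume that $Z$ lies in no hyperplane. By analyticity, no nonempty open subset of $Z$ does either. In particular $c\ge1$.

### Step 4. Two criteria for nullity

We show that $\mathcal I$ is null in each of the following situations.

* **(I)** There is a Nash submersion $\pi:Z\to\mathbb R^a$ with $\dim\pi(Z_T)\le a-c$ for all $T$, and $2a<cs$.
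* **(II)** $(j-c)s\le2(n-l)$.

In case (II), shrink $Z$ and let $\pi$ be a bi-Lipschitz Nash chart with bounded image, so that $a=l$. In both cases the sets $\pi(Z_T)$ lie in varieties of dimension at most $a-c$ and of bounded complexity.

Fix a large $r$. There is a polynomial $P\ne0$ of degree at most $r$ such that every component $O$ of $\{P\ne0\}$ satisfies
$$\mu\{T\in\mathcal P:\ \pi(Z_T)\cap O\ne\emptyset\}\lesssim r^{-c}.\tag{10}$$
Indeed, as $P$ and $O$ vary, the sets in (10) are semialgebraic, with complexity bounded in terms of $r$. By uniform sampling we can replace $\mu|_{\mathcal P}$ by a multiple of an empirical measure, with error at most $r^{-c}$ on all these sets. Polynomial partitioning then gives (10).

In case (II), also multiply $P$ by $O(r)$ linear factors, so that every $\pi^{-1}(O)$ has diameter at most $1/(2r)$. This only refines the cells. In both cases there are $O(r^a)$ cells.

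The part of $\mathcal I$ where $P\circ\pi=0$ has smaller dimension, so it is null. Cover it by the interior of a step set $\Omega_0$ with $\|\Omega_0\|\le r^{-a-1}$.

The compact set $\mathcal I\setminus\operatorname{int}\Omega_0$ splits into compact pieces, one for each cell. Their projections to $B$ are disjoint, and their projections to $\mathcal G$ have $\mu$-measure $O(r^{-c})$. Enlarging these projections slightly, we obtain a step neighbourhood $\Omega$ of $\mathcal I\setminus\operatorname{int}\Omega_0$ with $O(r^a)$ pieces. By (6) and (7) respectively,
$$\|\Omega\|^s\lesssim r^{a-cs/2}\quad\text{in case (I)},\qquad\|\Omega\|^s\lesssim r^{(j-c)s/2-(n-l)-\varepsilon s}\quad\text{in case (II)}.$$
Both bounds tend to zero as $r\to\infty$. By (8), $\|\Omega\cup\Omega_0\|\le\|\Omega\|+O(1/r)$. So $\mathcal I$ is null.

### Step 5. Families of hypersurfaces

**Lemma 8.** Suppose that $c=1$ and $j\ge2$. After further reductions as in Step 3, there is a Nash submersion $\pi:Z\to\mathbb R^a$ with $\dim\pi(Z_T)\le a-1$ for all $T$, and
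$$a\le\min(l,\ n-l-j+2).$$

*Proof.* In suitable Nash coordinates $(t_0,t)$ on $\mathcal P$, the manifold $\mathcal J$ is locally a graph $t_0=h(z,t)$. Here $t$ ranges over an open cube, possibly of dimension zero, and $d_zh\ne0$. Let
$$a=\max_z\ \dim\operatorname{span}_t\{d_zh(z,t)\}\le l.$$
Choose $z_0$ and $t^1,\dots,t^a$ that attain this maximum, and put $\pi=(h(\cdot,t^1),\dots,h(\cdot,t^a))$.

The map $\pi$ is a submersion off a semialgebraic subset of $Z$ of smaller dimension. Near any point outside that subset, maximality of $a$ shows that each $h(\cdot,t)$ is constant on the fibres of $\pi$. So there each $Z_T$ is a union of fibres, and $\dim\pi(Z_T)\le a-1$.

It remains to prove that $a\le b:=n-l-j+2$. By (9) we have $b\ge1$, so assume $a\ge2$. Choose an analytic curve $t(x)$ in the cube that passes so close to $t^1,\dots,t^a$ that the covectors $d_zh(z_0,t(x))$ span a space of dimension $a$. By analyticity, they do so on every subinterval. Let $T(x)$ be the plane with coordinates $(h(z_0,t(x)),t(x))$. Then $z_0\in T(x)$, and
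$$H(z,x):=h(z,t(x))-h(z_0,t(x))=0\quad\Longrightarrow\quad z\in T(x).$$

Fix a $b$-dimensional subspace $U$ of the normal space of $Z$ at $z_0$. This is possible because $j\ge2$. Both $U$ and the $j$-dimensional normal space $T(x)^\perp$ lie in the normal space of $Z_{T(x)}$ at $z_0$, which has dimension $n-l+1=b+j-1$. Hence they intersect nontrivially. On a subinterval, choose an analytic vector $0\ne u(x)\in U\cap T(x)^\perp$. Put $G(z,x)=(z-z_0)\cdot u(x)$, so that $G$ vanishes wherever $H$ does.

The functions $G(z,\cdot)$ span a space of analytic functions of dimension at most $b$. Shrink the interval around a point where the Wronskian of this space is nonzero. By Rolle's theorem, each nonzero member of the space then has at most $b-1$ zeros.

In this interval choose $x_1<\dots<x_a$ such that the covectors $d_zh(z_0,t(x_i))$ are independent. Choose a tangent vector on which they take the values $(-1)^i$. Moving slightly from $z_0$ in that direction, we find a nonempty open set of $z\in Z$ for which $H(z,x_i)$ has sign $(-1)^i$ for every $i$. For such $z$, the function $H(z,\cdot)$ has at least $a-1$ zeros, and hence so does $G(z,\cdot)$.

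This open set lies in no hyperplane, so it contains a point $z$ with $G(z,x_1)\ne0$. Therefore $a-1\le b-1$. ∎

### Step 6. Proof of the claim

If $c\ge j$, then (II) holds. So assume $c<j$. Then $l\le n-1$ by (9). Recall that $s>n-1$.

* If $c\ge2$, let $\pi$ be a chart. Then $2a=2l<2s\le cs$, so (I) holds.
* If $c=1$ and $j\ge3$, Lemma 8 gives $2a\le l+(n-l-1)<s$, so (I) holds.
* If $c=1$ and $j=2$, then either (II) holds or $s>2(n-l)$. In the second case Lemma 8 gives $2a\le2(n-l)<s$, so (I) holds.

This proves the claim, and with it Proposition 6 for $p=2$. ∎

## 6. Proof of Proposition 6 for $p>2$

Normalize $\|\widehat F\|_p=1$, and put $\Lambda=\beta(D)v^{-1/p'}$ and $\delta=K^{-1/2}$. Define $F_\nu$ as before, and choose unit vectors $w_\nu\in W_\nu$. Let $\phi\ge0$ be a Schwartz function on $\mathbb R$ with integral $1$ and Fourier support in $[-1,1]$. For a bounded interval $J$, set
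$$F_{\nu,J}(z)=F_\nu(z)\int1_J(z\cdot w_\nu-t)\,K\phi(Kt)\,dt.$$
This function has spectrum in $S_\nu^+$.

Apply Rubio de Francia's inequality to $\widehat F_\nu$ on lines parallel to $w_\nu$, and average in $t$. For non-overlapping intervals $J$ this gives
$$\sum_J\|\widehat F_{\nu,J}\|_p^p\lesssim\|\widehat F_\nu\|_p^p.$$
Let $V_\nu(x)$ be the supremum of the left side over finite families of non-overlapping intervals in $(-\infty,x]$. Then
$$\|\widehat F_{\nu,[x,y]}\|_p^p\le V_\nu(y)-V_\nu(x).$$
For integers $|k|\le2/\delta$, give the hyperplane $\{z\cdot w_\nu=k\delta\}$ the weight $V_\nu((k+1)\delta)-V_\nu(k\delta)$. The total weight is $O(1)$.

Take a cutting with parameter $r$. For a simplex $\Delta$, let $J(\nu,\Delta)$ be the union of the intervals $[k\delta,(k+1)\delta]$ whose hyperplanes meet the interior of $\Delta$. By convexity it is an interval. So the function $F_\Delta=\sum_\nu F_{\nu,J(\nu,\Delta)}$ satisfies $\|\widehat F_\Delta\|_p^p\lesssim1/r$, and (1) gives
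$$\|F_\Delta\|_{L^s(B)}\lesssim r^{-1/p}\Lambda.$$

Suppose that $z\in B\cap\Delta$ is at distance more than $3\delta$ from $\partial\Delta$. Then $J(\nu,\Delta)$ contains the interval of radius $\delta$ about $z\cdot w_\nu$. Hence, for every $h$,
$$|F(z)-F_\Delta(z)|\lesssim_hK^{-h}\sum_\nu|F_\nu(z)|.$$
The remaining points of $B$ lie within $3\delta$ of $O(r^n)$ hyperplanes, where Lemma 5 applies. Altogether,
$$\|F\|_{L^s(B)}\lesssim_\rho\big(r^{n/s-1/p}+r^n\delta^\gamma+K^{-1}\big)\Lambda.$$
Since $s>np$, the bracket becomes as small as we wish if we choose first $r$ and then $K$ large. ∎

The proofs of Theorems 1 and 3 are now complete.

## 7. Proof of Theorem 2

Unboundedness for $q<p'/\alpha_\Phi$ is Knapp's example.

**The bound on $\alpha_\Phi$.** Fix an interior point $u_0$. Consider the linear forms that, applied to $\Phi-\Phi(u_0)$, vanish to order at least $k$ at $u_0$. They form a subspace whose codimension is at most the number of nonconstant monomials of degree less than $k$. In a basis adapted to these subspaces, $\Phi$ maps the $\delta$-cube at $u_0$ into a box of volume $O(\delta^Q)$. Thus $\alpha_\Phi\le d/Q$.

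Since $Q\ge2n-d$, we have $2Q/d\ge\max(2,n-1)$ when $d\le3$ and $n>d$. For fixed $d$, $Q/n\to\infty$ as $n\to\infty$. For $d=4$ we have $Q\ge3n-18$, so $2Q/d\ge n-1$ when $n\ge16$. The three listed cases therefore follow from the first assertion of the theorem.

**Boundedness.** We may assume $\alpha_\Phi>0$. By interpolation with $L^1\to L^\infty$ we may also assume $p\ge2$. Put $q_0=\max(p'/\alpha_\Phi,q_n(p))$, so that $q_0\ge p$. Theorem 1 gives
$$\|E_\sigma f\|_{L^{q_0}(B_R)}\lesssim_\varepsilon R^\varepsilon\|f\|_{L^p(\sigma)}.\tag{11}$$

For $z\ne0$ and $u_0\in[0,1]^d$, the function $z\cdot(\Phi-\Phi(u_0))$ cannot vanish at $u_0$ to order greater than $d/\alpha_\Phi$. Compactness and van der Corput's lemma along lines then give $|\widehat\sigma(z)|\lesssim|z|^{-\gamma_0}$ for some $\gamma_0>0$.

*Sparse balls.* Let $\chi(\xi)=R^n\widehat\psi(R\xi)$. Let $B'$ be a ball containing $\operatorname{supp}\sigma+B$, and put $w=\sigma*|\chi|+1_{B'}$. The measure $w\,d\xi$ also satisfies (11), by Minkowski's inequality for the first term and the Hausdorff–Young inequality for the second.

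For points $z_1,\dots,z_N$, define on $B'$
$$A_if=w^{-1}\big[(e(z_i\cdot\xi)f\sigma)*\chi\big],\qquad\text{so that}\qquad E_w(A_if)(z)=\psi(z/R)E_\sigma f(z+z_i).$$
Each $A_i$ is bounded from $L^t(\sigma)$ to $L^t(w)$ for $t=2$ and $t=\infty$, uniformly in $R$. With respect to Lebesgue measure, the kernel of $A_iA_k^*$ is
$$w(\eta)^{-1}\int\chi(\eta-\xi)\overline{\chi(\eta'-\xi)}\,e((z_i-z_k)\cdot\xi)\,d\sigma(\xi)=O\big(R^C|z_i-z_k|^{-\gamma_0}\big).$$
The bound follows by Fourier inversion applied to the smooth amplitude, since $w\ge1$ on $B'$.

Suppose that the $z_i$ are $(2NR)^{C_1}$-separated, with $C_1$ large. Schur's test and interpolation with $t=\infty$ give $\sum_i\|A_if\|_{L^p(w)}^p\lesssim\|f\|_p^p$. Since $q_0\ge p$,
$$\sum_i\|E_\sigma f\|_{L^{q_0}(z_i+B_R)}^{q_0}\lesssim_\varepsilon R^\varepsilon\|f\|_p^{q_0}.\tag{12}$$

*Level sets.* Let $\|f\|_p=1$. Then $E_\sigma f$ is bounded and Lipschitz. So for a small constant $c_0$, it exceeds $\lambda/2$ in modulus within distance $c_0\lambda$ of any point where it exceeds $\lambda$. Let $X$ be a $c_0\lambda$-separated set of $N$ points in $\{|E_\sigma f|>\lambda\}$.

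Fix a large integer $J$, and put $R_0=1$ and $R_{k+1}=(2NR_k)^{C_1}$. For each $z\in X$ there is $k<J$ with
$$\#\big(X\cap(z+B_{R_{k+1}})\big)\le N^{1/J}\,\#\big(X\cap(z+B_{R_k})\big).$$
At least $N/J$ points share the same $k$. Take a maximal $R_{k+1}$-separated subset $\{z_i\}$ of these points. The disjoint balls $z_i+B_{R_k}$ then contain at least $N^{1-1/J}/J$ points of $X$. By (12), with $\varepsilon$ small in terms of $J$,
$$\lambda^{q_0+n}N^{1-1/J}\lesssim_JN^{1/J}.$$
It follows that
$$|\{|E_\sigma f|>\lambda\}|\lesssim_J\lambda^{\,n-(q_0+n)/(1-2/J)}.$$
The exponent tends to $-q_0$ as $J\to\infty$. Since $E_\sigma f$ is bounded, we get $\|E_\sigma f\|_q\lesssim1$ for every $q>q_0$. ∎

## 8. Rectangles do not suffice for all exponents

Gan, Guth and Oh [GGO, §1.4] made two conjectures for quadratic manifolds. The first is that $E:L^q\to L^q$ is bounded as soon as the estimate holds for a smooth bump function on the cube. The second is that $E:L^p\to L^q$ is bounded as soon as the estimate holds for bump functions adapted to all rectangles. Both are false.

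Identify $\mathbb R^4$ with $\mathbb C^2$, and let
$$\Phi(u)=(u,H(u))\in\mathbb R^7,\qquad H(u)=\big(|u_1|^2-|u_2|^2,\ 2\operatorname{Re}u_1\bar u_2,\ 2\operatorname{Im}u_1\bar u_2\big).$$

**Proposition 9.** Let $7/2<q<4$. Then $\|Ef\|_q\lesssim\|f\|_q$ uniformly over the affine images $f$ of a fixed bump function that are supported in $[0,1]^4$. However, $E$ is unbounded from $L^\infty$ to $L^q$.

*Proof.* Write $z=(x,t)\in\mathbb R^4\times\mathbb R^3$. The quadratic form $t\cdot H$ has eigenvalues $\pm|t|$, each with multiplicity two.

Let $f$ be such an affine image, with support of volume $V\le1$. Since $\|\widehat f\|_1\lesssim1$, we have $|Ef(x,t)|\lesssim\min(V,|t|^{-2})$. Also $\|Ef(\cdot,t)\|_2^2\lesssim V$. So for $q>7/2$,
$$\|Ef\|_q^q\lesssim V\int_{\mathbb R^3}\min(V,|t|^{-2})^{q-2}\,dt\lesssim V^{q-5/2}\le V\sim\|f\|_q^q.$$

Now let $f(u)=e(\lambda|u|^2)\chi(u)$, where $\chi$ is a fixed bump function and $\lambda$ is large. Suppose that $\big||t|-\lambda\big|\le1$. In orthonormal coordinates depending on $t$, the quadratic part of the phase is
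$$(\lambda-|t|)|u'|^2+(\lambda+|t|)|u''|^2,\qquad u',u''\in\mathbb R^2.$$
By Plancherel's theorem,
$$\|Ef(\cdot,t)\|_2\sim1,\qquad\|x'Ef(\cdot,t)\|_2\lesssim1,\qquad\|x''Ef(\cdot,t)\|_2\lesssim\lambda.$$
So half of the $L^2$ mass lies in a set of measure $O(\lambda^2)$, and Hölder's inequality gives $\|Ef(\cdot,t)\|_q^q\gtrsim\lambda^{2-q}$. These values of $t$ fill a shell of volume $\sim\lambda^2$. Hence $\|Ef\|_q^q\gtrsim\lambda^{4-q}$, which tends to infinity. ∎
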